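\documentclass{article}
\usepackage{fullpage,natbib,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\nnz}{\operatorname{nnz}}

\begin{document}
\title{Near-optimal bounds for all loss functions\\ from a single sample via $\ell_2$ layering}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Importance sampling reduces a regression problem with $n$ rows and $d$ features to a small weighted subset. The probabilities are normally designed for one loss function, and near-optimal sample sizes are known only for particular families of losses. We show that one distribution, computed in input sparsity time from $\ell_2$ leverage scores and without knowing the loss, serves all of them. A single sample approximates $\sum_i h(a_ix)$ simultaneously for all $x$ and all convex or regular unimodal losses $h$. These may be asymmetric, bounded, or of any growth rate, and may be chosen after the sample is drawn. We also prove a lower bound for each individual loss. For every such loss that is centered at the origin, and $d\gtrsim\log n$, the sampling complexity is
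\[
\tilde\Theta\big(\min\{n,\ \eps^{-2}d\,\Gamma_h\}\big),\qquad
\Gamma_h=\sup_{t}\ \sup_{1\le|\lambda|\le\sqrt d}\ \frac{h(\lambda t)}{\lambda^2h(t)}.
\]
Thus knowing the loss saves at most polylogarithmic factors in the worst case. As applications, the same sample is a coreset for logistic, hinge and probit regression, and gives $(1\pm\eps)$ subspace embeddings for all symmetric norms with a lower $q$-estimate, using $d^{\max\{1,q/2\}}\operatorname{poly}(\eps^{-1},\log n)$ rows.
\end{abstract}

\tableofcontents

\section{Introduction}
Subsampling replaces a data set that is too large to process by a few reweighted points. In applications the data are often reduced first and the model is settled later: one compares robust losses, tunes their thresholds, or changes the link function. Coreset theory proceeds in the opposite order. It fixes the loss, derives an importance measure from it, and analyzes that measure. We study whether this specialization is needed.

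\textbf{General setting.}
Let $A\in\R^{n\times d}$ have rows $a_1,\dots,a_n$ and let $h\colon\R\to\R_{\ge0}$. For weights $w_i\ge0$ we write
\[
f_h(x)=\sum_{i=1}^n h(a_ix),\qquad \tilde f_h(x)=\sum_{i=1}^n w_i\,h(a_ix).
\]
Real responses are included by appending a column, and binary labels by changing the signs of rows. The weights form an \emph{$\eps$-coreset} if $\tilde f_h(x)=(1\pm\eps)f_h(x)$ for all $x\in\R^d$. Its size is the number of nonzero weights. The notation $\tilde O$ hides polylogarithmic factors in $n$, $1/\eps$ and the inverse failure probability $1/\delta$.

\textbf{Importance subsampling.}
An importance sampling scheme keeps row $i$ independently with some probability $p_i>0$ and gives it weight $1/p_i$. The sensitivity framework \citep{LS10,FSS20} takes $p_i$ proportional to $\sup_x h(a_ix)/f_h(x)$. If these suprema sum to $\mathfrak S$, it uses $\tilde O(\eps^{-2}\mathfrak Sd)$ samples, where the factor $d$ comes from the VC dimension. \citet{MO24} reached $\tilde O(\eps^{-2}(\mathfrak S+d))$ for $h(t)=|t|^p$ with $p\in[1,2]$ by adding $\ell_2$ leverage scores to the probabilities, and deduced a bound for logistic regression. Among the open directions they list are probit regression and more general loss functions.

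\textbf{General loss functions.}
We work with the following class.

\begin{definition}[loss functions]\label{def:loss}
A continuous function $h\colon\R\to\R_{\ge0}$ is a \emph{loss of order $K\ge1$} if its sublevel sets are intervals and
\begin{equation}\label{eq:order}
h(\lambda t)-h(t)\le K(\lambda-1)\,h(2\lambda t)\qquad\text{for all }t\in\R,\ \lambda\ge1.
\end{equation}
It is \emph{centered} if $\inf h=0<\sup h$ and $h$ is monotone on each of $(-\infty,0]$ and $[0,\infty)$.
\end{definition}

Every nonnegative convex function is a loss of order $1$. Every continuous unimodal function with $h(\lambda t)\le\lambda^Kh(t)$ for $\lambda\ge1$ is a loss of order $K$ (Lemma~\ref{lem:examples}). This covers the usual nonconvex $M$-estimators. A nonconstant convex loss becomes centered after shifting its argument and its values.

\begin{definition}[growth]\label{def:growth}
For $r\ge1$, let $\Gamma_h(r)\in[1,\infty]$ be the least constant with $h(\lambda t)\le\Gamma_h(r)\lambda^2h(t)$ for all $t\in\R$ and $1\le|\lambda|\le r$. Let $\kappa_h\in[1,\infty]$ be the least constant with $h(2t)\le\kappa_hh(t)$ for all $t$. We abbreviate $\Gamma_h=\Gamma_h(\sqrt d)$.
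\end{definition}

Since $\lambda$ may be negative, $\Gamma_h$ measures both asymmetry and growth beyond quadratic.

\begin{question}\label{q:main}
\textit{What is the sampling complexity of a given loss function, and must the probabilities be tailored to the loss in order to attain it?}
\end{question}

\subsection{Our contribution}
We begin with a lower bound that applies to each loss separately.

\begin{theorem}[Informal restatement of Theorem~\ref{thm:lower}]\label{thm:lower-inf}
Let $h$ be a centered loss and $n\ge d\gtrsim\log n$. In the worst case, every $\frac12$-coreset for $h$ has size $\tilde\Omega(\min\{n,d\,\Gamma_h\})$. Every importance sampling scheme with expected relative error $\eps$ needs $\tilde\Omega(\min\{n,\eps^{-2}d\,\Gamma_h\})$ samples.
\end{theorem}

Our main result is an upper bound for a sample that depends on $A$ alone. It is stated in terms of
\[
f_h^+(x)=\max\{f_h(x),f_h(4x)\},\qquad
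f_h^*(x)=\max_{1\le|\lambda|\le256\sqrt d}\frac{f_h(\lambda x)}{\lambda^2}.
\]

\begin{theorem}[Informal restatement of Theorem~\ref{thm:main}]\label{thm:main-inf}
Given $A$ and $\eta\in(0,1]$, one can draw a weighted sample of $\tilde O(d/\eta^2)$ rows in time $\tilde O(\nnz(A)+n+d^\omega)$ such that the following holds with probability $1-\delta$. Simultaneously for all $x\in\R^d$, all $K\ge 1$ and all losses $h$ of order $K$,
\begin{equation}\label{eq:master}
|\tilde f_h(x)-f_h(x)|\ \le\ K\Big(\eta\sqrt{f_h^+(x)\,f_h^*(x)}+\eta^2f_h^*(x)\Big).
\end{equation}
\end{theorem}

Here $\omega$ is the exponent of matrix multiplication. The inequality makes no assumption on the data. If $f_h^+=O(f_h)$ and $f_h^*\le\Gamma f_h$, it gives an $\eps$-coreset of size $\tilde O(\eps^{-2}d\,\Gamma)$. Together the two theorems answer Question~\ref{q:main}.

\begin{corollary}[Informal restatement of Corollary~\ref{cor:class}]
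For every centered loss and $n\ge d\gtrsim\log n$, the complexity of importance sampling is $\tilde\Theta(\min\{n,\eps^{-2}d\,\Gamma_h\})$. It is attained by probabilities that depend on $h$ only through a common oversampling factor. If $h(0)=0$, it is at most $\tilde O(\eps^{-2})$ times the worst-case total sensitivity.
\end{corollary}

So for losses that vanish at zero, the VC dimension factor of the sensitivity framework disappears from the worst-case bound. Table~\ref{tab} lists some examples.

\begin{table}[ht]
\centering
\begin{tabular}{ll}
\hline
Loss & Sampling complexity\\ \hline
even, at most quadratic growth (Huber, Tukey, Cauchy, Welsch) & $\eps^{-2}d$\\
$|t|^p$ & $\eps^{-2}d^{\max\{1,p/2\}}$\\
$t^2(1+|t|^{p-2})$, $p>2$ & $\eps^{-2}d^{p/2}$\\
quantile and expectile loss at level $\tau\le1/2$ & $\eps^{-2}d/\tau$\\
$\cosh t-1$, exponential, logistic, hinge & $n$\\ \hline
\end{tabular}
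\caption{Worst-case complexity up to polylogarithmic factors, capped at $n$.}\label{tab}
\end{table}

Inequality \eqref{eq:master} only involves the growth of the \emph{sum} $f_h$, so it remains useful when $\Gamma_h=\infty$. Following \citet{MSSW18,MOP22}, let $\mu_p$ be the least constant with $\|Ax\|_p^p\le\mu_p\|(Ax)^+\|_p^p$ for all $x$, where $(\cdot)^+$ is the entrywise positive part.

\begin{theorem}[Informal restatement of Theorem~\ref{thm:binary}]
Let $h$ be a nondecreasing loss with $h(t)=\Theta(1+t^p)$ for $t\ge0$, such as the logistic, hinge or $p$-generalized probit loss. Then the sample is an $\eps$-coreset once it has $\tilde O(\eps^{-2}\mu_pd^{\max\{1,p/2\}})$ rows.
\end{theorem}

The sample also preserves objectives that are not sums over rows. A norm on $\R^n$ is \emph{symmetric} if it is invariant under permutations and sign changes. It has a \emph{lower $q$-estimate with constant $b$} if $\sum_l\|y_l\|^q\le b\,\|\sum_ly_l\|^q$ for disjointly supported vectors $y_l$.

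\begin{theorem}[Informal restatement of Theorem~\ref{thm:norms}]
With $\tilde O(\eps^{-q-3}\,b\,d^{\max\{1,q/2\}})$ rows, the sample is a $(1\pm\eps)$ subspace embedding simultaneously for all symmetric norms that have a lower $q$-estimate with constant $b$.
\end{theorem}

\subsection{Comparison to related work}
For a fixed $\ell_p$ norm, sampling by Lewis weights needs $\tilde O(\eps^{-2}d^{\max\{1,p/2\}})$ rows \citep{BLM89,CP15,WY23b}. Lower bounds are given by \citet{LWW21}. Recent work removes the logarithms in the dimension by methods other than independent sampling \citep{RR26,PT26}. Sampling by $\ell_p$ sensitivities was analyzed by \citet{WY23a} and \citet{MO24}. For these individual losses our bounds have more logarithmic factors than the specialized ones.

The two closest works concern general losses. \citet{MMWY22} bound the total sensitivity of $M$-estimators with growth of degree $p$ by $\tilde O(d^{\max\{1,p/2\}})$. Their general coresets are larger by a factor of $d$. \citet{JLLS24} obtain near-linear size for essentially symmetric losses with at most quadratic growth and a polynomial lower growth bound. Their weights are computed from the loss, and their general guarantee covers a prescribed range of objective values. They allow a different loss in each row, which we do not. Theorem~\ref{thm:main-inf} needs no symmetry, no upper or lower growth bound and no restriction on the range, and one sample works for all losses. We are not aware of an earlier characterization of the sample size for every loss.

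For logistic regression, \citet{MO24} improved the $\tilde O(\eps^{-2}\mu_1^2d)$ bound of \citet{MMR21} to $\tilde O(\eps^{-2}\mu_1d)$. For $p$-generalized probit regression \citep{MOP22}, the bound of \citet{WY23b} is $\tilde O(\eps^{-2}\mu_pd^{1+\max\{1,p/2\}})$. For general symmetric norms, \citet{SWYZZ19} obtain an approximation factor that grows with $\sqrt d$. For Orlicz norms of degree $q$, \citet{MMWY22} obtain $(1\pm\eps)$ embeddings with about $d^{1+\max\{1,q/2\}}$ rows.

Several ingredients of our proofs are known. \citet{VX12} bound sensitivities by peeling off small dominating subsets, and \citet{FHHP11} sample edges according to a peeling of forests. \citet{MMWY22} bound sensitivities by hashing rows into buckets. Our algorithm uses the uniform sampling argument of \citet{CLMMPS15}. Treating large and small coordinates separately is common for $M$-estimators \citep{CW15,CWW19}. The perceptron argument for covering numbers is from \citet{Zhang02}, and the chaining follows \citet{BLM89}. Our hard instance develops an example for asymmetric losses in \citet[Section~1.3]{JLLS24}. The step that makes everything independent of the loss is the covering bound of Lemma~\ref{lem:cover}, together with the variance-sensitive way in which it is used.

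\section{New universal subsampling bounds}
The analysis rests on one observation. Suppose that $|a_ix|\le2\|A_Bx\|_2$ for all $x$, where $B$ is a block of $O(d)$ rows. Then $a_ix$ is a linear function of $A_Bx$ with a short coefficient vector. If $\sum_{j\in B}\min\{1,(a_jx)^2\}\le k$, then $A_Bx$ is a $k$-sparse vector plus a vector of squared length at most $k$. For the purpose of a union bound, each part has dimension about $k$ rather than $d$. If there are many disjoint blocks to choose from, we can pick for each $x$ those where $k$ is small. None of this refers to a loss.

\subsection{Outline of the analysis}
We describe the steps here and give complete proofs in the appendix.

\subsubsection{Layering the rows}
Split the rows at random into $L$ blocks of $64d$ rows. A leverage score argument shows that typically half of the rows are dominated, in the above sense, by most blocks. These rows form a class of depth $L$. We remove them and repeat. A row of depth $L$ is sampled with probability about $\alpha/L$. Each of the $O(\log n)$ classes contributes $O(\alpha d)$ rows.

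\subsubsection{Bounds on covering numbers}
Let $T(x)$ be the sum of $\min\{1,(a_ix)^2\}$ over all entries of size at least $1/(32\sqrt d)$. Smaller entries cannot add up to much within a block, which explains the range of $\lambda$ in $f_h^*$. Most blocks have $k=O(T(x)/L)$. Consequently, all monotone functions of the predictions of a class can be encoded at precision $\rho$ with $\tilde O(T(x)/(L\rho^2))$ bits.

\subsubsection{Bounding the error on ramps}
A ramp is a bounded monotone Lipschitz function that vanishes below a fixed threshold. Only the $N(x)$ rows with $a_ix>1$ contribute to its variance. In Bernstein's inequality, the factor $1/L$ in the entropy cancels the factor $L$ in the weights. Chaining then bounds the error on every ramp by $\tilde O(\sqrt{N(x)T(x)/\alpha}+T(x)/\alpha)$. Keeping $N$ and $T$ apart is what makes the final sample size linear in $\Gamma_h$.

\subsubsection{Outline of the main proof}
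We cut a loss at the points where its value doubles. Each piece is a rescaled ramp, except for one bounded piece that is handled by the VC dimension. Over all pieces, the terms $N$ add up to $O(f_h^+)$ and the terms $T$ to $\tilde O(f_h^*)$. The Cauchy--Schwarz inequality gives \eqref{eq:master}.

\section{Applications to binary regression and symmetric norms}
For the losses of binary regression, the definition of $\mu_p$ gives
\[
f_h(x)=\Omega\big((n+\|Ax\|_p^p)/\mu_p\big),\qquad f_h(\lambda x)=O\big(n+|\lambda|^p\|Ax\|_p^p\big).
\]
Inserting these into \eqref{eq:master} is the whole proof. Domination is unaffected by the signs of the rows, so the sample can be drawn before the labels are known.

For symmetric norms we use the covering bound at a single precision. It shows that the number of entries of $Ax$ above any threshold is preserved, up to a slight shift of the threshold and an error proportional to $T$. Integration turns this into a comparison of the sums of the $k$ largest entries for all $k$, and these control every symmetric norm. Examples are Orlicz norms whose function has growth of degree $q$, where $b=1$, and the top-$k$ norm, where $q=1$ and $b=n/k$. The case of $\ell_q$ shows that the exponent of $d$ cannot be improved.

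\section{Conclusion and open directions}
We determined the worst-case complexity of importance sampling for every centered loss, up to polylogarithmic factors. One distribution, built from $\ell_2$ leverage scores, attains it for all of these losses at once.

Our sample size contains a factor $\log^7n$ that we have not optimized. Some dependence on $n$ is expected, since the total sensitivity of the Tukey loss can be $\Omega(d\log n)$ \citep{MMWY22}. Our lower bound includes the factor $\eps^{-2}$ only for importance sampling, and the dependence on $\eps$ for symmetric norms is probably not optimal. The comparison with total sensitivity concerns the worst case over all matrices and does not give an $\tilde O(\eps^{-2}(\mathfrak S+d))$ bound for each single matrix. It would also be interesting to extend the method to losses of several linear predictions, as in multiclass models.

\newpage
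\appendix
\section{Setting}
Throughout, $n\ge d\ge2$, $n\ge3$ and $\delta\in(0,1/2)$. We set
\[
s=64d,\qquad \Lambda=\ln^2n+\ln(1/\delta).
\]
The symbol $\lesssim$ hides absolute constants. For $B\subseteq[n]$, the matrix $A_B$ consists of the rows in $B$. The relative error of a weighted sample is the least $\eps$ for which it is an $\eps$-coreset.

\begin{lemma}\label{lem:examples}
A convex function $h\colon\R\to\R_{\ge0}$ is a loss of order $1$. A continuous $h\ge0$ whose sublevel sets are intervals, and which satisfies $h(\lambda t)\le\lambda^Kh(t)$ for all $t$ and $\lambda\ge1$, is a loss of order $K$ for $K\ge1$.
\end{lemma}
\begin{proof}
In the convex case, comparing slopes gives $h(\lambda t)-h(t)\le\frac{\lambda-1}{\lambda}\big(h(2\lambda t)-h(\lambda t)\big)$. In the second case we may assume $h(\lambda t)>h(t)$. Then $h(2\lambda t)\ge h(\lambda t)$, since sublevel sets are intervals. Moreover, $h(\lambda t)-h(t)\le(1-\lambda^{-K})h(\lambda t)\le K(\lambda-1)h(\lambda t)$.
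\end{proof}

\section{Lower bound for every loss}
\begin{theorem}\label{thm:lower}
Let $h$ be a centered loss and $n\ge d\ge1600\ln n$. Put $r=\sqrt{d/(400\ln n)}$ and $m^*=d\,\Gamma_h(r)/\ln n$.
\begin{enumerate}
\item[(a)] There is a matrix with at most $n$ rows and $d$ columns for which every $\frac12$-coreset has size $\Omega(\min\{n,m^*\})$. If $h(0)=0$, its total sensitivity is also $\Omega(\min\{n,m^*\})$.
\item[(b)] For each $\eps\in(0,1/25]$ there is such a matrix for which every importance sampling scheme with expected relative error at most $\eps$ has expected size $\Omega(\min\{n,m^*/\eps^2\})$.
\end{enumerate}
The implied constants are absolute.
\end{theorem}

\begin{proof}
\emph{The instance.} We construct a block diagonal matrix with $k$ parts of $m$ rows each, where $n\ge km=\Omega(\min\{n,m^*\})$, and numbers $u>0$ and $0\le u'\le u/(6m)$. Each part will admit the following queries:
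\begin{itemize}
\item a \emph{flat} query, under which each of its rows has loss $u'$;
\item for each of its rows a \emph{spike} query, under which that row has loss $u$ and the others have loss at most $u'$.
\end{itemize}
The parts use disjoint columns, so their queries can be combined freely.

If $\Gamma_h(r)<24$, take the identity matrix with $k=d$ and $m=1$. Suitable values $u,u'$ of $h$ exist because $\inf h=0<\sup h$.

Otherwise choose $t$ and $1\le|\lambda|\le r$ such that $u=h(\lambda t)>0$ and $u'=h(t)$ satisfy
\[
u\ge\min\{\Gamma_h(r)/2,\,12n\}\,\lambda^2u'.
\]
In particular $t\ne0$. Let $d'=\lceil325\lambda^2\ln n\rceil$, so that $d'+1\le400\lambda^2\ln n\le d$. Put $k=\lfloor d/(d'+1)\rfloor$ and $m=\min\{\lfloor u/(6u')\rfloor,\lfloor n/k\rfloor\}$, where $u/0=\infty$. Then $k\ge d/(800\lambda^2\ln n)$ and $\lfloor u/(6u')\rfloor\ge\min\{\Gamma_h(r)/24,n\}\lambda^2$, which gives the claimed size of $km$.

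There are unit vectors $v_1,\dots,v_m\in\R^{d'}$ with $|\langle v_i,v_j\rangle|\le1/(9|\lambda|)$ for $i\ne j$. Indeed, by Hoeffding's inequality, normalized random sign vectors fail with probability at most $n^2\exp(-d'/(162\lambda^2))<1$. Each part has the rows $(v_i,1)$, and unused columns are zero. The flat query is $(0,t)$.

As $h$ is monotone on the half-line containing $t$, there is $c\in\{3t/4,5t/4\}$ such that $h\le u'$ within distance $|t|/4$ of $c$. The spike query for row $j$ is $((\lambda t-c)v_j,\,c)$. Row $j$ then takes the value $\lambda t$. Since $|\lambda t-c|\le\frac94|\lambda t|$, all other rows take values within $|t|/4$ of $c$.

\emph{Part (a).} A coreset with fewer than $km/2$ rows misses a row in more than $k/2$ parts. Let $x$ be the spike query of a missed row in each of these parts and flat elsewhere. Let $x'$ be flat everywhere. Then $\tilde f_h(x)\le\tilde f_h(x')$, so a $\frac12$-coreset would satisfy
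\[
\tfrac14ku<\tfrac12f_h(x)\le\tfrac32f_h(x')=\tfrac32kmu'\le\tfrac14ku,
\]
a contradiction. If $h(0)=0$, a spike query in one part and the zero query in the others show that every row has sensitivity at least $6/7$.

\emph{Part (b).} Let $R=\min\{n,\lfloor(25\eps)^{-2}\rfloor\}$ and repeat each row $R$ times. If this gives more than $n$ rows, first decrease $m$ and $k$ until $n/4\le kmR\le n$. In either case $kmR=\Omega(\min\{n,m^*/\eps^2\})$.

Suppose the expected sample size is at most $kmR/8$. Then at least $k/2$ parts contain a row whose copies have total sampling probability at most $R/4$. Fix such a part and row. The set $I$ of its copies with $p_i\le1/2$ has $|I|\ge R/2$, and $|w_i-1|\ge1$ always holds for $i\in I$. Symmetrization and Khintchine's inequality \citep[Chapters 4 and 6]{LT91} give, with independent random signs $\sigma_i$,
\[
\E\Big|\sum_{i\in I}(w_i-1)\Big|\ge\tfrac12\E\Big|\sum_{i\in I}\sigma_i(w_i-1)\Big|\ge\frac{\sqrt{|I|}}{2\sqrt2}\ge\frac{\sqrt R}{4}.
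\]
Let $Z$ and $Z'$ be the signed errors of this part under the spike query of that row and under the flat query. Both have mean zero. Integrating out the weights outside $I$ by Jensen's inequality yields
\[
\E\max\{Z,Z'\}=\tfrac12\E|Z-Z'|\ge\tfrac12(u-u')\frac{\sqrt R}{4}\ge\frac{5u\sqrt R}{48}.
\]
In each such part choose the query with the larger signed error, and use the flat query in the other parts. The expected total error is at least $5ku\sqrt R/96$, whereas the objective is at most $7kRu/6$. The expected relative error therefore exceeds $1/(25\sqrt R)\ge\eps$.
\end{proof}

\section{Preliminaries}
We use three standard facts.

\emph{Bernstein's inequality.} If the $X_i$ are independent with mean zero, $|X_i|\le b$ and $\sum_i\E X_i^2\le\sigma^2$, then $\Pr(|\sum_iX_i|>\sigma\sqrt{2t}+bt)\le2e^{-t}$ for all $t>0$.

\emph{Sauer's lemma for halfspaces.} On at most $n$ points of $\R^k$, the halfspaces $\{y:\langle y,u\rangle>0\}$ cut out at most $(n+1)^k$ subsets.

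\emph{Ky Fan dominance} \citep[Chapter IV]{Bhatia97}. Let $\sigma_k(y)$ be the sum of the $k$ largest absolute entries of $y\in\R^n$. If $\sigma_k(y)\le\sigma_k(y')$ for all $k$, then $\|y\|\le\|y'\|$ for every symmetric norm.

\begin{definition}[layering]\label{def:layering}
A set $B\subseteq[n]$ \emph{dominates} row $i$ if $|a_ix|\le2\|A_Bx\|_2$ for all $x$. A \emph{layering} partitions $[n]$ into a remainder of fewer than $s$ rows and at most $\log_2n$ \emph{classes}. Each class $C$ comes with $L=L(C)\ge1$ pairwise disjoint subsets of $[n]$ of size $s$, called its \emph{blocks}. We require that $|C|\le2sL$, and that every row of $C$ is dominated by at least $L/2$ of these blocks.
\end{definition}

\begin{definition}[sampling]\label{def:sampling}
Fix a layering and $\alpha\ge1$. Put $p_i=1$ on the remainder and $p_i=1/\max\{1,\lfloor L(C)/\alpha\rfloor\}$ for $i\in C$. Independently for each $i$, set $w_i=1/p_i$ with probability $p_i$, and $w_i=0$ otherwise.
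\end{definition}

The weights are integers. Since $p_i\le2\alpha/L(C)$, the expected size is at most $s+4s\alpha\log_2n$. We call a class \emph{sampled} if its probability is less than one. In that case $L\ge\alpha$ and $1/p_i\le L/\alpha\le n/(s\alpha)$. All other rows have $w_i=1$ and cause no error.

\section{Computing a layering}
\begin{lemma}\label{lem:layering}
Every matrix has a layering. One can be computed with probability at least $1-\delta$ using $\tilde O(\nnz(A)+n+d^\omega)$ arithmetic operations.
\end{lemma}
\begin{proof}
Let $\tau_i(B)\in[0,\infty]$ be the least $\tau$ with $|a_ix|^2\le\tau\|A_Bx\|_2^2$ for all $x$. Thus $B$ dominates $i$ exactly when $\tau_i(B)\le4$. Start with $Q=[n]$ and repeat the following attempt while $|Q|\ge s$.
\begin{enumerate}
\item Choose $L=\lfloor|Q|/s\rfloor$ disjoint subsets of $Q$ of size $s$ uniformly at random as blocks.
\item Draw $O(\log(n/\delta))$ of these blocks independently. For each drawn $B$ and each $i\in Q$, estimate $\tau_i(B)$ within a factor of $2$.
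\item Accept row $i$ if its estimate is at most $2$ for at least $3/4$ of the draws. If at least half of $Q$ is accepted, make the accepted rows a class and remove them from $Q$.
\end{enumerate}

By Hoeffding's inequality we may assume, for all rows and attempts, that the fractions of draws with $\tau_i\le1$ and with $\tau_i\le4$ are within $1/8$ of the corresponding fractions among all $L$ blocks. Then an accepted row is dominated by at least half of the blocks. Also, a row is accepted whenever $\tau_i\le1$ for at least $7/8$ of the blocks. As $|Q|\le2sL$ and each new class halves $Q$, the output is a layering.

It remains to bound the number of attempts. Take a uniform $i\in Q$ and an independent uniform $s$-subset $B$ of $Q$. If $i\in B$, then $\tau_i(B)\le1$. Given $i\notin B$ and the set $B\cup\{i\}$, the index $i$ is uniform in this set. We have $\tau_i(B)>1$ exactly when the leverage score of $i$ within $B\cup\{i\}$ exceeds $1/2$. Leverage scores sum to at most $d$, so $\Pr(\tau_i(B)>1)\le2d/(s+1)<1/32$.

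By Markov's inequality, with probability at least $1/2$, at most a $1/16$ fraction of the pairs $(i,B)$ in an attempt have $\tau_i(B)>1$. In that case at least half of the rows are accepted. Hence $O(\log(n/\delta))$ attempts suffice with the required probability.

The estimates are computed as in \citet{CLMMPS15}. If $a_i$ lies in the row space of $A_B$, then $\tau_i(B)=\|a_iA_B^{+}\|_2^2$, where $A_B^{+}$ is the pseudoinverse. Otherwise $\tau_i(B)=\infty$. A Gaussian vector in the kernel of $A_B$ distinguishes these cases, and a Gaussian projection to $O(\log(n/\delta))$ dimensions estimates the norms. This costs $\tilde O(\nnz(A)+n+d^\omega)$ operations per block.
\end{proof}

\section{Bounds on covering numbers}
Fix a class $C$ with $L$ blocks. For an integer $k\ge1$, call a block $B$ \emph{$k$-light for $x$} if $\sum_{j\in B}\min\{1,(a_jx)^2\}\le k$. Let $X_k$ be the set of $x$ for which at least $3L/4$ blocks are $k$-light.

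\begin{lemma}\label{lem:cover}
For each $k\ge1$ and $\rho\in\{1,\frac12,\frac14,\dots\}$ there is a set $\mathcal V_{k,\rho}\subseteq[0,1]^C$ with
\[
\ln|\mathcal V_{k,\rho}|\lesssim k\rho^{-2}\ln^2n
\]
and the following property. For every $x\in X_k$ there is $z\in\R^C$ with $|z_i-a_ix|\le\rho$ for all $i\in C$, such that $(\chi(z_i))_{i\in C}\in\mathcal V_{k,\rho}$ for every nondecreasing $\chi\colon\R\to\{0,\rho,2\rho,\dots,1\}$.
\end{lemma}

\begin{proof}
Whenever $B$ dominates $i$, the functional $A_Bx\mapsto a_ix$ is well defined and has norm at most $2$. We fix once and for all a vector $c_{iB}\in\R^B$ with $\|c_{iB}\|_2\le2$ and $a_ix=\langle c_{iB},A_Bx\rangle$ for all $x$.

Let $x\in X_k$. Every row of $C$ is dominated by at least $L/4$ light blocks. So for any subset of $C$, some light block dominates at least a quarter of it. Greedy selection gives a sequence of $O(\ln n)$ light blocks that together dominate $C$. Assign each row to the first of them that dominates it. There are $\exp(O(\ln^2n))$ possible sequences, and the sequence determines the assignment.

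Consider one selected block $B$, let $I$ be the rows assigned to it, and write $c_i=c_{iB}$. Split $A_Bx=u+v$, where $u$ contains the entries of absolute value greater than $1$. The support $S$ of $u$ has at most $k$ elements, and $\|v\|_2^2\le k$.

Start with $\tilde v=0$. While some $i\in I$ has $|\langle c_i,v-\tilde v\rangle|>\rho$, add $\pm(\rho/4)c_i$ to $\tilde v$, using the sign of that inner product. Each step decreases $\|v-\tilde v\|_2^2$ by at least
\[
2\cdot\frac\rho4\cdot\rho-\frac{\rho^2}{16}\cdot4=\frac{\rho^2}4 .
\]
The process therefore stops after at most $4k/\rho^2$ steps. Put $z_i=\langle c_i,u+\tilde v\rangle$ for $i\in I$. Then $|z_i-a_ix|\le\rho$.

Let $\mathcal V_{k,\rho}$ consist of all vectors $(\chi(z_i))_{i\in C}$ obtained in this way. We count their restrictions to $I$. There are at most $(n+1)^k$ choices for $S$ and $(2n+1)^{4k/\rho^2}$ choices for $\tilde v$. Fix both. The restriction is determined by the $1/\rho$ sets $\{i\in I:\chi(z_i)\ge l\rho\}$. Each has the form
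\[
\{i\in I:\langle c_i,u\rangle+\langle c_i,\tilde v\rangle-\theta>0\}
\]
for some $\theta\in\R$. This is a halfspace on the fixed points $(c_i|_S,\langle c_i,\tilde v\rangle,1)$ in dimension at most $k+2$. By Sauer's lemma there are at most $(n+1)^{k+2}$ possibilities for each set. Thus each selected block contributes $O(k\rho^{-2}\ln n)$ to $\ln|\mathcal V_{k,\rho}|$.
\end{proof}

We next relate $k$ to quantities that do not depend on the layering. Let $\psi(t)=\min\{1,t^2\}$ if $|t|\ge1/(32\sqrt d)$, and $\psi(t)=0$ otherwise. Define
\[
N(x)=|\{i\in[n]:a_ix>1\}|,\qquad T(x)=\sum_{i=1}^n\psi(a_ix),\qquad
\mathcal D=\{\pm2^l:l\in\mathbb N,\ 2\le2^l\le64\sqrt d\}.
\]
We write $N_C(x)$ for the count restricted to $C$.

\begin{lemma}\label{lem:T}
If $N_C(x)\ge1$, then $x\in X_k$ for some integer $1\le k\le16T(x)/L$. Moreover, for every $x$,
\begin{equation}\label{eq:TN}
T(x)\le4\sum_{\lambda\in\mathcal D}\lambda^{-2}N(\lambda x).
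\end{equation}
\end{lemma}
\begin{proof}
Let $T_B=\sum_{j\in B}\psi(a_jx)$. Since $s/(32\sqrt d)^2=1/16$, we have $\sum_{j\in B}\min\{1,(a_jx)^2\}\le T_B+1/16$. Suppose $a_ix>1$ for some $i\in C$. A block that dominates $i$ has $\|A_Bx\|_2^2>1/4$ and hence $T_B>3/16$. The blocks are disjoint, so $T(x)\ge3L/32$. At least $3L/4$ blocks have $T_B\le4T(x)/L$. Therefore $x\in X_k$ for
\[
k=\Big\lceil\frac{4T(x)}L+\frac1{16}\Big\rceil\le\frac{4T(x)}L+\frac{17}{16}\le\frac{16T(x)}L .
\]
For \eqref{eq:TN}, let $\psi(t)>0$ and take the least $l\ge1$ with $2^l|t|>1$. Then $2^l\le64\sqrt d$ and $\psi(t)\le4\cdot4^{-l}$. Summing over the rows proves the claim.
\end{proof}

\section{Bounding the error on ramps}
For a sampled class $C$ with $L$ blocks, write $E_C(v)=\sum_{i\in C}(w_i-1)v_i$ and $M_k=k\Lambda L/\alpha$. Note that $M_k\ge1$. The next lemma defines the only event that we need.

\begin{lemma}\label{lem:event}
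With probability at least $1-\delta/2$, both of the following hold.
\begin{enumerate}
\item For all sampled classes $C$, integers $k,j\ge1$, $v\in\mathcal V_{k,2^{-j}}$ and $v'\in\{0\}\cup\mathcal V_{k,2^{1-j}}$,
\begin{equation}\label{eq:net}
|E_C(v-v')|\lesssim2^j\|v-v'\|_2\sqrt{M_k}+4^j\|v-v'\|_\infty M_k .
\end{equation}
\item For all sets $U=\{i\in[n]:a_ix>\theta\}$ with $x\in\R^d$ and $\theta\in\R$,
\begin{equation}\label{eq:half}
\Big|\sum_{i\in U}(w_i-1)\Big|\lesssim\sqrt{|U|\,n\Lambda/\alpha}+n\Lambda/\alpha .
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
In a sampled class, both $|w_i-1|$ and the variance of $w_i$ are at most $L/\alpha$. Apply Bernstein's inequality with $t=c\,k4^j\Lambda$, for a large absolute constant $c$. By Lemma~\ref{lem:cover} there are $\exp(O(k4^j\ln^2n))$ pairs $(v,v')$. Since $\Lambda\ge\ln(n/\delta)$, the failure probabilities sum to at most $\delta/4$ over all $C$, $k$ and $j$.

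For \eqref{eq:half}, use $L/\alpha\le n/(s\alpha)$ and $t=c\,d\Lambda$, with a union bound over the at most $(n+1)^{d+1}$ sets $U$.
\end{proof}

A \emph{ramp} is a nondecreasing $1$-Lipschitz function $\phi\colon\R\to[0,1]$ that vanishes on $(-\infty,2]$. Put $\beta=\Lambda\ln^3n/\alpha$.

\begin{lemma}\label{lem:ramp}
On the event of Lemma~\ref{lem:event}, for all $x$ and all ramps $\phi$,
\[
\Big|\sum_{i=1}^n(w_i-1)\phi(a_ix)\Big|\lesssim\sqrt{\beta N(x)T(x)}+\beta T(x).
\]
\end{lemma}
\begin{proof}
Consider a sampled class $C$ and let $y=(\phi(a_ix))_{i\in C}$ and $\nu=N_C(x)$. If $\nu=0$, then $y=0$. Otherwise take $k$ from Lemma~\ref{lem:T} and put $M=M_k\le16\Lambda T(x)/\alpha$.

For $j\ge1$, let $z^{(j)}$ be the vector from Lemma~\ref{lem:cover} for $\rho=2^{-j}$. Let $v_j\in\mathcal V_{k,2^{-j}}$ be obtained by rounding $\phi(z^{(j)})$ down to multiples of $2^{-j}$, and let $v_0=0$. Then $\|v_j-y\|_\infty\le2^{1-j}$. Both $y$ and all $v_j$ are supported on $U=\{i\in C:a_ix>3/2\}$, which has at most $\nu$ elements. Thus $v_j-v_{j-1}$ has at most $\nu$ nonzero entries, each of size at most $6\cdot2^{-j}$. By \eqref{eq:net},
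\[
|E_C(v_j-v_{j-1})|\lesssim\sqrt{\nu M}+2^jM.
\]
Let $J\ge1$ be minimal with $4^JM\ge\nu$. Then $J\lesssim\ln n$ and $2^JM\le2M+2\sqrt{\nu M}$. Summing over $j\le J$ gives $|E_C(v_J)|\lesssim\ln n\sqrt{\nu M}+M$.

For the remainder $y-v_J$, let $v\in\mathcal V_{k,1/4}$ be the indicator of $z^{(2)}_i>5/4$. It equals $1$ on $U$ and vanishes where $a_ix\le1$. Hence \eqref{eq:net} gives $\sum_{i\in U}w_i\le\nu+|E_C(v)|\lesssim\nu+M$. Since $2^{-J}\le\sqrt{M/\nu}$, we obtain
\[
|E_C(y-v_J)|\le2^{1-J}\sum_{i\in U}(w_i+1)\lesssim\sqrt{\nu M}+M .
\]
Altogether, $|E_C(y)|\lesssim\ln n\sqrt{N_C(x)\Lambda T(x)/\alpha}+\Lambda T(x)/\alpha$. Sum over the $O(\ln n)$ classes and apply the Cauchy--Schwarz inequality.
\end{proof}

\section{Proof of the main theorem}
\begin{theorem}\label{thm:main}
There is an absolute constant $c_0$ with the following property. Fix a layering of $A$, let $\eta\in(0,1]$, and sample as in Definition~\ref{def:sampling} with $\alpha\ge c_0\eta^{-2}\Lambda\ln^4n$. With probability at least $1-\delta$, the sample has $O(\alpha d\log n)$ rows, and \eqref{eq:master} holds simultaneously for all $x\in\R^d$, all $K\ge1$ and all losses $h$ of order $K$.

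In particular, let $\kappa,\Gamma\ge1$, $\eps\in(0,1)$ and $\eta=\eps/(2K\sqrt{\kappa\Gamma})$. Then the sample is an $\eps$-coreset for every loss of order $K$ with $f_h^+\le\kappa f_h$ and $f_h^*\le\Gamma f_h$. For the smallest admissible $\alpha$, its size is
\[
O\big(K^2\kappa\,\Gamma\,\eps^{-2}d\,\log^5n\,(\log^2n+\log(1/\delta))\big).
\]
\end{theorem}

\begin{proof}
By Chernoff's bound, the size bound fails with probability at most $\delta/2$. Assume the event of Lemma~\ref{lem:event}. The rest of the proof is deterministic.

\emph{Reduction to monotone losses.} We claim that $h(t)=g^{(1)}(t)+g^{(2)}(-t)$, where each $g\in\{g^{(1)},g^{(2)}\}$ is continuous, nonnegative and nondecreasing, and satisfies
\begin{equation}\label{eq:greg}
g(t')-g(t)\le2K\,\frac{t'-t}{t}\,g(2t')\qquad(0<t<t').
\end{equation}
If $h$ is monotone, take one of the two functions to be zero. Otherwise $h$ is nonincreasing to the left and nondecreasing to the right of a minimizer $c$. Put
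\[
g^{(1)}(t)=h(\max\{t,c\})-h(c)/2,\qquad g^{(2)}(t)=h(\min\{-t,c\})-h(c)/2.
\]
For $g^{(1)}$, inequality \eqref{eq:greg} is trivial if $t'\le c$. If $t'>c$, apply \eqref{eq:order} to the points $\max\{t,c\}<t'$ and use $h(2t')\le2g^{(1)}(2t')$. The argument for $g^{(2)}$ is symmetric. Both summands are at most $h$, so it suffices to bound the error for a single $g$.

\emph{Cutting $g$ into pieces.} We may assume $g\not\equiv0$. For each integer $j$ with $2^j>g(0)$, let
\[
t_j=\sup\{t\ge0:g(2t)\le2^j\}\in(0,\infty].
\]
These numbers are nondecreasing and tend to infinity. If $t_j<\infty$, then $g(2t_j)=2^j$, and we define
\[
g_j(t)=g\big(\min\{\max\{t,t_j\},t_{j+1}\}\big)-g(t_j).
\]
All sums over $j$ below range over these indices. If $g(0)>0$, let $j_0$ be the least integer with $2^{j_0}>g(0)$ and put $g_*(t)=g(\min\{t,t_{j_0}\})$. If $g(0)=0$, put $g_*=0$, and note that $g(t_j)\le2^j\to0$ as $j\to-\infty$. In both cases, telescoping gives
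\[
g=g_*+\sum_jg_j,\qquad0\le g_*\le2g(0).
\]

\emph{The ramps.} We have $0\le g_j\le2^{j+1}$, and by \eqref{eq:greg} the function $g_j$ has Lipschitz constant at most $2^{j+2}K/t_j$. Hence $\phi_j(u)=g_j(ut_j/2)/(2^{j+1}K)$ is a ramp. With $x_j=2x/t_j$, we have $g_j(a_ix)=2^{j+1}K\phi_j(a_ix_j)$.

Let $\lambda\in\R$. If $\lambda a_ix_j>1$, then $4\lambda a_ix>2t_j$, and so $2^j\le g(4\lambda a_ix)$. Summing a geometric series for each row gives
\[
\sum_j2^jN(\lambda x_j)\le2f_g(4\lambda x).
\]
Taking $\lambda=1$, and then using \eqref{eq:TN}, we obtain
\[
\sum_j2^jN(x_j)\le2f_g^+(x),\qquad
\sum_j2^jT(x_j)\le8\sum_{\lambda\in\mathcal D}\frac{f_g(4\lambda x)}{\lambda^2}\lesssim\ln n\cdot f_g^*(x).
\]
By Lemma~\ref{lem:ramp} and the Cauchy--Schwarz inequality, the total error of the pieces $g_j$ is
\begin{equation}\label{eq:pieces}
\lesssim K\Big(\sqrt{\beta\ln n\cdot f_g^+(x)f_g^*(x)}+\beta\ln n\cdot f_g^*(x)\Big).
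\end{equation}

\emph{The bounded piece.} Write $g_*(t)=\int_0^{2g(0)}\one[g_*(t)>r]\,dr$. The sets $U_r=\{i:g_*(a_ix)>r\}$ are of the form covered by \eqref{eq:half}, and $\int|U_r|\,dr\le f_g(x)$. By the Cauchy--Schwarz inequality, the error of $g_*$ is
\[
\lesssim\sqrt{\beta f_g(x)\,n\,g(0)}+\beta\,n\,g(0).
\]
Monotonicity gives $n\,g(0)\le f_g(x)+f_g(-x)\le2f_g^*(x)$. So this error is also bounded by \eqref{eq:pieces}.

Since $\beta\ln n\le\eta^2/c_0$, a large enough $c_0$ gives \eqref{eq:master}. The last statement follows by substitution.
\end{proof}

Lemma~\ref{lem:layering} supplies the running time claimed in Theorem~\ref{thm:main-inf}, after rescaling $\delta$.

\begin{corollary}\label{cor:class}
Let $h$ be a centered loss of order $K$, let $n\ge d\ge1600\ln n$ and $\eps\in(0,1/25]$. Over matrices with at most $n$ rows and $d$ columns, the worst-case expected size that importance sampling needs for expected relative error $\eps$ is
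\[
\tilde\Theta\big(\min\{n,\ \eps^{-2}d\,\Gamma_h\}\big).
\]
The hidden constants and powers of logarithms depend only on $K$ and $\kappa_h$. If $h(0)=0$, this quantity is $\tilde O(\eps^{-2}\mathfrak S_h)$, where $\mathfrak S_h$ is the supremum of the total sensitivity over these matrices.
\end{corollary}
\begin{proof}
Let $r\ge2$ be as in Theorem~\ref{thm:lower}. If $\kappa_h=\infty$, then $\Gamma_h(2)=\infty$, and that theorem gives the lower bound $\Omega(n)$. Otherwise $h(\lambda t)\le\kappa_h^{1+\log_2\lambda}h(t)$ for $\lambda\ge1$, since sublevel sets are intervals. Consequently $\Gamma_h(r)$, $\Gamma_h$ and $\Gamma_h(256\sqrt d)$ agree up to factors polylogarithmic in $n$. The lower bound, and Theorem~\ref{thm:lower-inf}, follow from Theorem~\ref{thm:lower}.

For the upper bound, either keep all rows or apply Theorem~\ref{thm:main} with accuracy $\eps/2$, $\kappa=\kappa_h^2$, $\Gamma=\Gamma_h(256\sqrt d)$ and $\delta=\eps/(2n)$. On the failure event the relative error is at most $\max_i|w_i-1|\le n$, so the expected relative error is at most $\eps$. The last claim follows from Theorem~\ref{thm:lower}(a).
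\end{proof}

\section{Application to binary regression}
\begin{theorem}\label{thm:binary}
Let $p\ge1$ and let $h$ be a nondecreasing loss with $h(t)=\Theta(1+t^p)$ for $t\ge0$. If $\mu_p<\infty$, then Theorem~\ref{thm:main} gives an $\eps$-coreset of size $\tilde O(\eps^{-2}\mu_pd^{\max\{1,p/2\}})$, with constants depending on $h$ and $p$. This applies to the logistic loss $\ln(1+e^t)$ and the hinge loss $\max\{0,1+t\}$ with $p=1$, and to the $p$-generalized probit loss.
\end{theorem}
\begin{proof}
We may assume $\mu_p\ge1$. First, $f_h(x)=\Omega(\|(Ax)^+\|_p^p)=\Omega(\|Ax\|_p^p/\mu_p)$. By continuity there is $\theta>0$ with $h(-\theta)>0$. If half of the rows have $a_ix\ge-\theta$, then $f_h(x)=\Omega(n)$. Otherwise $\|Ax\|_p^p\ge n\theta^p/2$. In both cases
\[
n+\|Ax\|_p^p=O(\mu_pf_h(x)).
\]
Since $h(t)=O(1+|t|^p)$ on $\R$, we get $f_h(\lambda x)=O(\mu_p|\lambda|^pf_h(x))$ for $|\lambda|\ge1$. Hence $f_h^*=O(\mu_pd^{\max\{0,p/2-1\}}f_h)$. Also $h(4t)\le h(t)$ for $t\le0$ and $h(4t)=O(h(t))$ for $t\ge0$, so $f_h^+=O(f_h)$. Now apply Theorem~\ref{thm:main}.

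The logistic and hinge losses are convex and grow linearly. The probit loss is $h(t)=-\ln G(t)$ with $G(t)=Z^{-1}\int_t^\infty e^{-|u|^p/p}\,du$, where $Z$ normalizes the density. It is nondecreasing, and it is convex because the tail function of a log-concave density is log-concave. For $t\ge0$ we have $Z^{-1}e^{-(t+1)^p/p}\le G(t)\le\frac12e^{-t^p/p}$, which gives the required growth.
\end{proof}

\section{Application to symmetric norms}
Let $\tilde N(x)=\sum_iw_i\one[a_ix>1]$.

\begin{lemma}\label{lem:count}
On the event of Lemma~\ref{lem:event}, for all $x$ and $\rho\in\{1,\frac12,\frac14,\dots\}$, with $x'=(1+\rho)x$,
\[
\max\big\{\tilde N(x)-(1+\rho)N(x'),\ \ N(x)-(1+\rho)\tilde N(x')\big\}\lesssim\frac{\Lambda\ln n}{\alpha\rho^3}\,T(x').
\]
\end{lemma}
\begin{proof}
It suffices to consider sampled classes $C$ with $N_C(x')\ge1$, since all other rows contribute nonpositive terms. Take $k$ from Lemma~\ref{lem:T} and $z$ from Lemma~\ref{lem:cover}, both for the point $x'$, at precision $\rho/2$. The indicator $v$ of $z_i>1+\rho/2$ belongs to $\mathcal V_{k,\rho/2}$ and satisfies $\one[a_ix>1]\le v_i\le\one[a_ix'>1]$. By \eqref{eq:net} and the inequality of arithmetic and geometric means,
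\[
|E_C(v)|\le\tfrac\rho2\|v\|_1+O(\rho^{-3}M_k).
\]
Thus each of $\sum_{i\in C}w_iv_i$ and $\|v\|_1$ is at most $1+\rho$ times the other, plus $O(\rho^{-3}M_k)$. Use $M_k\le16\Lambda T(x')/\alpha$ and sum over the classes.
\end{proof}

For $y=Ax$, list each value $|y_i|$ exactly $w_i$ times. Let $\tilde y\in\R^n$ consist of the $n$ largest entries of this list, padded with zeros if necessary. It depends only on the sampled rows and their weights.

\begin{theorem}\label{thm:norms}
Let $q,b\ge1$ and $\eps\in(0,1/2)$. There is a constant $c_q$ such that, if
\[
\alpha\ge c_q\,b\,d^{\max\{0,q/2-1\}}\eps^{-q-3}\Lambda\ln^{q+1}n,
\]
then with probability at least $1-\delta$ we have $\|\tilde y\|=(1\pm\eps)\|Ax\|$ simultaneously for all $x$ and all symmetric norms that have a lower $q$-estimate with constant $b$.
\end{theorem}
\begin{proof}
Assume the event of Lemma~\ref{lem:event} and choose a power of two $\rho\in(\eps/16,\eps/8]$. For $t>0$, let
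\[
\nu(t)=|\{i:|y_i|>t\}|,\qquad\tilde\nu(t)=\sum_iw_i\one[|y_i|>t],\qquad t'=t/(1+\rho).
\]
Apply Lemma~\ref{lem:count} to $\pm x/t$ and use \eqref{eq:TN}. For some $\gamma\lesssim\Lambda\ln n/(\alpha\rho^3)$, this gives
\begin{equation}\label{eq:dist}
\max\{\tilde\nu(t)-(1+\rho)\nu(t'),\ \nu(t)-(1+\rho)\tilde\nu(t')\}\le\gamma\sum_\lambda\lambda^{-2}\nu(t'/\lambda),
\end{equation}
where $\lambda$ ranges over the positive elements of $\mathcal D$. We have $\gamma\le1$ if $c_q$ is large.

Let $y^\downarrow$ be the nonincreasing rearrangement of $|y|$, continued by zeros. For an integer $m\ge1$, define $P_my\in\R^n$ by $(P_my)_j=\frac1m\sum_{l=1}^my^\downarrow_{(j-1)m+l}$. For $k\le n$,
\[
\sigma_k(\tilde y)=\int_0^\infty\min\{k,\tilde\nu(t)\}\,dt,\qquad
\sigma_k(P_my)=\int_0^\infty\min\{k,\nu(t)/m\}\,dt.
\]
Put $m_\lambda=\lfloor\lambda^2/\gamma\rfloor\ge\lambda^2/(2\gamma)$ and $e=2\sum_\lambda\lambda P_{m_\lambda}y$. The function $\min\{k,\cdot\}$ is subadditive, and $\sigma_k$ is additive on nonnegative nonincreasing vectors. Integrating \eqref{eq:dist} therefore gives
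\[
\sigma_k(\tilde y)\le\sigma_k\big((1+\rho)^2y^\downarrow+e\big),\qquad
\sigma_k(y)\le\sigma_k\big((1+\rho)^2\tilde y^\downarrow+e\big).
\]
By Ky Fan dominance, each of $\|y\|$ and $\|\tilde y\|$ is at most $(1+\rho)^2$ times the other, plus $\|e\|$.

Finally, $P_my$ is the average of $m$ vectors that are rearrangements of disjoint pieces of $|y|$. H\"older's inequality and the lower $q$-estimate give $\|P_my\|\le(b/m)^{1/q}\|y\|$. Hence
\[
\|e\|\le2\sum_\lambda\lambda\Big(\frac{2b\gamma}{\lambda^2}\Big)^{1/q}\|y\|
\lesssim\ln n\,(b\gamma)^{1/q}d^{\max\{0,1/2-1/q\}}\|y\|.
\]
For large $c_q$ this is at most $\eps\|y\|/2$, which completes the proof.
\end{proof}

\end{document}
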